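\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{clm}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\inte}{int}

\title[Weakly coupled quadratic polynomials]{Weakly coupled quadratic polynomials with sinks at almost every parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider small perturbations of the product of $d\ge2$ copies of the real quadratic family. We prove that Jakobson's theorem does not extend to this setting: there are $C^\infty$ families, arbitrarily close to the product family, in which Lebesgue almost every map has a sink. They have infinitely many sinks at almost every stochastic parameter of the quadratic family. Neither independent parameters nor domination by one factor prevents such sinks.
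\end{abstract}

\maketitle

\section{Introduction}

Let $Q_c(x)=c-x^2$, where $-\frac14\le c\le2$. A \emph{sink} of a smooth map is a periodic orbit whose multipliers all have modulus less than one. The parameter $c$ is \emph{regular} if $Q_c$ has a sink, and \emph{stochastic} if $Q_c$ has an absolutely continuous invariant probability measure (a.c.i.p.). The two cases exclude each other and cover almost every parameter \cite{L2}. Jakobson \cite{J} proved that the stochastic parameters have positive measure. His theorem holds for every smooth family close enough to the quadratic one; see for example \cite{T1}. In the plane, Berger \cite{B1} obtained SRB measures, for a positive measure set of parameters, in every $C^2$-small perturbation of the family $(Q_a(x),0)$.

Much less is known when several directions expand. Viana \cite{V} found open sets of maps with two positive Lyapunov exponents by driving a quadratic map with an expanding circle map. Gao and Shen \cite{GS} obtained two positive exponents and an a.c.i.p.\ for
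$$(x,y)\mapsto (Q_a^m(x),\,Q_b(y)+\alpha\varphi(x)),$$
with $a,b$ Misiurewicz--Thurston, $Q_a$ topologically exact, $m$ large, $\alpha$ small and $\varphi$ a polynomial of odd degree. They asked whether this holds for a positive measure set of pairs $(a,b)$. Benedicks--Carleson bases were treated in \cite{G}. Beyond skew-products, Berger and Yoccoz \cite{BY} proposed to extend Jakobson's theorem to perturbations of the family $Q_a\times Q_a$.

The results above suggest that every family close to the product should inherit its chaotic attractor for a positive measure set of parameters. We show that this is false. Even the weakest conclusion of Jakobson's theorem, that the parameters without sinks have positive measure, can fail. Norms below are taken with all variables and parameters in $[-3,3]$. We call $Q_c$ \emph{exact} if it is topologically exact on $[c-c^2,c]$.

\begin{maintheorem}
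Let $d\ge2$, $k\ge1$ and $\varepsilon>0$. There is a $C^\infty$ map $B$ with $\|B\|_{C^k}<\varepsilon$ such that the family
$$F_a(x_1,\dots,x_d)=(Q_a(x_1),\dots,Q_a(x_d))+B(x_1,\dots,x_d,a)$$
has the following properties.
\begin{itemize}
\item[(i)] For Lebesgue almost every $a\in[-\frac14,2]$, $F_a$ has a sink.
\item[(ii)] For almost every stochastic parameter $a$, $F_a$ has infinitely many sinks.
\item[(iii)] For almost every $a$ such that $Q_a$ is exact, each cube of side $\varepsilon$ in $[a-a^2,a]^d$ meets the basin of a sink. Hence no invariant probability measure of $F_a$ contains such a cube in its support.
\end{itemize}
\end{maintheorem}

It does not help to give each factor its own parameter, nor to make one factor dominate as in \cite{GS}.

\begin{thm}\label{thm:several}
Each of the families
$$Q_{a_1}\times\dots\times Q_{a_d}\quad(d\ge2),\qquad Q_{a_1}^m\times Q_{a_2}\quad(m\ge2)$$
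has $C^\infty$ perturbations, arbitrarily small in any $C^k$ norm, with infinitely many sinks at almost every parameter for which all the $Q_{a_j}$ are exact. The analogue of \textup{(iii)} also holds.
\end{thm}

Since sinks persist, the phenomenon is not confined to a thin set of families.

\begin{cor}\label{cor:open}
Given $d\ge2$, $k\ge1$ and $\varepsilon>0$, there is a $C^1$-open set of families $(F_a)$ in which the parameters $a\in[-\frac14,2]$ without sinks have measure less than $\varepsilon$. It contains polynomial families which are $\varepsilon$-close in the $C^k$ norm to $Q_a\times\dots\times Q_a$.
\end{cor}

\begin{rmk}
We do not prove that the sinks attract almost every orbit, and we do not exclude an a.c.i.p.\ whose support avoids their basins. The problem in \cite{BY}, as stated there, asks for \emph{some} open set of good families accumulating on the product. We do not settle it; we show that the attractor of the product does not persist in a full neighborhood. Our perturbations are not skew-products over a quadratic base, so they do not contradict a positive answer to the question in \cite{GS}.
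\end{rmk}

The closest earlier results are those of Berger \cite{B2}, who used parablenders to construct open sets of families in which a generic family has infinitely many sinks at every parameter. See also \cite{BCP,Bi,X}. Our task differs in that the family is prescribed, its stochastic maps have only repelling cycles, and the perturbation must be small over the whole parameter interval. From \cite{B2} we take the principle that a coincidence which holds to high order in the parameter can be made persistent by a small perturbation.

Most of the proof concerns a skew-product in which $x=x_1$ drives $y=x_2$. In \S\ref{sec:words} we build a coupling through which the itinerary of $x$ can add a sequence of tiny numbers to $y$. The topological entropy of a typical quadratic map exceeds its Lyapunov exponent, so $x$ supplies digits faster than $y$ uses them. This is the mechanism of the data rate theorem of control theory \cite{TM}. It allows us to steer the critical point of $y$ back to itself, with rescaled return map $Y\mapsto C+A-Y^2$. Here $A$ is the rescaled parameter and $C$ is at our disposal (Lemma \ref{lem:return}).

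Suitable compositions of these maps are independent of $A$ to any given order (Lemma \ref{lem:echo}). The recursion behind this is of Thue--Morse type, as in the concatenated pulse sequences of \cite{KL}. We obtain in Proposition \ref{prop:connection} a persistent connection from an attracting to a repelling cycle of the fibre dynamics. In \S\ref{sec:proof} the connection is closed up into sinks. In the absence of domination this uses the familiar mixing of directions by small shears; compare \cite{BDP}.

It remains open whether $B$ can be chosen independent of the parameter, and whether Jakobson's theorem holds for prevalent couplings.

\section{Preliminaries}

\subsection{Typical parameters}

The regular parameters form an open and dense set \cite{GSw,L1}. Almost every non-regular parameter $c$ lies in $(1,2)$ and has the following properties. We call such $c$ \emph{typical}.
\begin{itemize}
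\item[(T1)] All cycles of $Q_c$ are repelling and $Q_c$ is at most finitely renormalizable \cite{L2}. Let $p=p(c)\ge1$ be the period of the last renormalization, and $I_c$ the interval with endpoints $Q_c^p(0)$ and $Q_c^{2p}(0)$. Then $0\in\inte I_c$ and $Q_c^p:I_c\to I_c$ is topologically exact.
\item[(T2)] $Q_c$ has a unique a.c.i.p.\ $\mu_c$, which is equivalent to Lebesgue measure on $\bigcup_iQ_c^i(I_c)$. Its entropy equals its Lyapunov exponent $\lambda(c)>0$. It is ergodic, and it is mixing if $p=1$ \cite{L2,K,Le}.
\item[(T3)] The critical orbit is equidistributed with respect to $\mu_c$, and we have $\frac1n\log|(Q_c^n)'(c)|\to\lambda(c)$ \cite{AM}.
\item[(T4)] $\varsigma(c):=\sum_{i\ge0}1/(Q_c^i)'(c)\ne0$ \cite{T2}.
\end{itemize}
By (T3) the critical orbit is infinite. Hence neither $0$ nor any preperiodic point is a critical value of an iterate. We use this without comment when taking inverse branches. Put
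$$h(c)=\tfrac1p\,h_{\rm top}(Q_c^p|I_c),\qquad \ell(c)=\max_i|Q_c^i(I_c)|.$$
We always have $\lambda(c)\le h(c)\le\log2$. If $p=1$, then $h(c)>\frac12\log2$.

\begin{lem}\label{lem:gap}
Let $c_n\to c$, where $c$ and all the $c_n$ are typical.
\begin{itemize}
\item[(i)] If $p(c_n)=p(c)$ for all $n$, then $\limsup\lambda(c_n)<h(c)$.
\item[(ii)] If $p(c_n)\ne p(c)$ for all $n$, then $p(c_n)\to\infty$ and $\ell(c_n)\to0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We combine results of \cite{DT,DM}. Suppose that $\lim\lambda(c_n)\ge h(c)$ along a subsequence. The entropies of the $\mu_{c_n}$ are then bounded away from zero. By \cite[Theorem 1.2]{DT}, a further subsequence converges to an invariant measure $\mu'$ with $\mu_c\ll\mu'$. As $0$ is not periodic for $Q_c$, metric entropy is upper semicontinuous along this sequence \cite[Theorem 1.1]{DT}. So $\mu'$ has entropy at least $h(c)$.

Since $I_{c_n}\to I_c$, the measure $\mu'$ is carried by the transitive cycle $\bigcup_iQ_c^i(I_c)$. This cycle has a unique measure of maximal entropy, which is ergodic \cite{H}. Thus this measure is $\mu'$, and $\mu'=\mu_c$. But an S-unimodal map of positive entropy has an absolutely continuous measure of maximal entropy only if it is pre-Chebyshev \cite[\S5.1]{DM}, and then its critical orbit is finite. Applied to the last renormalization of $Q_c$, this contradicts (T3).

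(ii) The parameter $c$ is interior to a renormalization window of period $p(c)$. It lies outside the closures of the finitely many windows of any given larger period. Hence $p(c_n)\to\infty$. The preimages of $0$ are dense in $[c-c^2,c]$. So, given $\delta>0$, there is $l$ such that for large $n$ every interval of length $\delta$ in $[c_n-c_n^2,c_n]$ contains two $Q_{c_n}$-preimages of $0$ of different orders at most $l$. In one interval $Q_{c_n}^i(I_{c_n})$, all such orders are congruent modulo $p(c_n)$. Thus $\ell(c_n)<\delta$ for large $n$.
\end{proof}

\subsection{The critical orbit}

\begin{lem}\label{lem:critical}
Let $b$ be typical, $f=Q_b$ and $\lambda=\lambda(b)$. Let $q\in I_b$ be periodic and let $n_0$ be a multiple of $p(b)$. There are $K>0$ and infinitely many $n\in n_0\N$ with the following property. For each $\gamma\in\{0,q\}$ there is $z\in f(I_b)$ with $f^{n-1}(z)=\gamma$ such that the numbers $D_i=(f^{i-1})'(z)$, $1\le i\le n$, satisfy
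\begin{gather*}
\max_i\big|\log|D_i|-\lambda i\big|=o(n),\qquad |z-b|\le K/|D_n|,\\
\sum_{i=1}^n1/|D_i|\le K,\qquad \sum_{i=1}^n1/D_i=\varsigma(b)+o(1).
\end{gather*}
The two values of $|D_n|$ differ by a factor at most $K$. Moreover, $\inte I_b$ contains periodic points of Lyapunov exponent at most $\lambda/2+o(1)$.
\end{lem}

\begin{proof}
Put $v_i=f^i(0)$, $\Delta_i=(f^{i-1})'(b)$ and $S_n=|\Delta_n|^{-1}\sum_{1\le i<n}|\Delta_i/v_i|$. Then $S_{n+1}=(S_n+1/|v_n|)/|2v_n|$. If $S_n\ge K_1$ for all large $n$, then
$$\log S_{n+1}-\log S_n\le\log(|v_n|+1/K_1)-\log|v_n|-\log|2v_n|.$$
By (T3), the averages of the right side tend to $\int\log(1+1/(K_1|v|))\,d\mu_b-\lambda$. For large $K_1$ this is negative, so $S_n\to0$, a contradiction. Hence $S_{n'}\le K_1$ for infinitely many $n'$.

For such $n'$, let $J\subset f(I_b)$ be the interval of length $1/(10K_1|\Delta_{n'}|)$ with right endpoint $b$. By induction on $i\le n'$, the distortion of $f^{i-1}|J$ is at most $2$, because $\sum_{j<i}|f^{j-1}(J)|/|v_j|\le\frac15$. So $|f^{n'-1}(J)|\ge1/(20K_1)$. By exactness there is $n\in n_0\N$, with $0\le n-n'$ bounded, such that $f^{n-1}(J)=I_b$. Choose $z\in J$ with $f^{n-1}(z)=\gamma$. The last $n-n'$ factors of $D_n$ range over a finite set of nonzero numbers, so $|D_i|\asymp|\Delta_{\min(i,n')}|$. The estimates follow from (T3) and dominated convergence.

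Finally, $f^n$ maps $[0,|J|^{1/2}]$ over itself. It has a fixed point there, with multiplier $O(|D_n|^{1/2})$.
\end{proof}

\subsection{Horseshoes}

\begin{lem}\label{lem:horseshoe}
Let $a$ be typical, $g=Q_a^m$ and $0<h_0<mh(a)$. Let $q\in\inte I_a$ be periodic. There are a disc $U\subset\C$ centered at $q$ with $U\cap\R\subset I_a$, a multiple $n_0$ of $p(a)$, and real inverse branches $\tau_0,\dots,\tau_S$ of $g^{n_0}$, such that $S>e^{h_0n_0}$, $\tau_0(q)=q$, and the $\tau_i$ are univalent near $\overline U$ and map $\overline U$ to disjoint subsets of $U$.

In particular $\inte I_a$ contains a periodic point whose exponent for $g$ exceeds $h_0$.
\end{lem}

\begin{proof}
Take $h_0<h_1<mh(a)$. By the horseshoe theorem \cite{MS}, there are arbitrarily large $l\in p(a)\N$ and intervals $J\subset I_a$ containing $s\ge e^{h_1l}$ intervals with disjoint interiors whose $g^l$-images cover $J$. The critical values of $g^l$ are real and cut $J$ into $j\le ml+1$ open pieces. Each piece is the diffeomorphic image of $s$ disjoint subintervals of $J$, and at least $(s-2j)/j$ of these are compactly contained in a single piece.

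This defines a self-map of the set of pieces. Composing along one of its cycles, we get an open interval $J'$ and more than $e^{h_0n'}$ inverse branches of some $g^{n'}$ which map $J'$ compactly into itself. They extend univalently to $(\C\setminus\R)\cup J'$. By the Schwarz lemma they map the disc with diameter $J'$ compactly into itself.

Let $\tau$ be one of them, with fixed point $q'$. By exactness, an inverse branch $\kappa_1$ sends a small disc $U$ about $q$ into the disc with diameter $J'$, and an inverse branch $\kappa_2$ sends $q'$ into $U$. Fix $i$ large, and consider $\kappa_2\circ\tau^i\circ\omega\circ\kappa_1$, where $\omega$ runs over all compositions of a given great length. The orders of all these branches may be taken to be multiples of the period of $q$. Adding the branch which fixes $q$, we obtain the first assertion.

Among the $S^i$ compositions of length $i$, one has a real image of length $O(S^{-i})$. By the Koebe theorem, for large $i$ its fixed point has exponent greater than $h_0$.
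\end{proof}

\section{Admissible words}\label{sec:words}

\subsection{The setting}

Let $P_t=Q_{a_1}^m\times Q_{a_2}\times\dots\times Q_{a_d}$, where $t=(a_1,\dots,a_d)\in T$. We write $x,y,a,b$ for $x_1,x_2,a_1,a_2$, and put $g=Q_a^m$, $f=Q_b$. Three cases will be treated together.
\begin{itemize}
\item[(I)] $m=1$, and $T$ is the diagonal of $(1,2)^d$.
\item[(II)] $m=1$ and $T=(1,2)^d$.
\item[(III)] $m\ge2$, $d=2$ and $T=(1,2)^2$.
\end{itemize}
Let $E$ be the set of $t\in T$ whose entries are all typical, with a given period $p$. In cases (II) and (III) we take $p=1$. The intervals $I_{a_j}$ vary continuously on $E$.

A \emph{box} is the intersection of $T$ with a product of open intervals whose endpoints are regular. If $W$ is a box, then $E\cap W$ has compact closure in $W$. If each point of a set $E'\subset E$ is given a neighborhood, then $E'$ can be covered by countably many disjoint boxes, each inside one of these neighborhoods. To see this, take nested locally finite partitions of $(1,2)$ by regular points, with mesh tending to zero, and keep the maximal suitable boxes.

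We call a perturbation \emph{small} if it can be chosen in any prescribed $C^\infty$ neighborhood of zero. A countable sum of small perturbations is small.

Fix $t^0\in E$, with first two entries $a^0,b^0$. We shall work in a neighborhood $W_0$ of $t^0$, which will be shrunk finitely many times. In case (II), exchange the first two coordinates if necessary so that $h(b^0)\le h(a^0)$. Then $h(b^0)\le mh(a^0)$ in all three cases. By Lemma \ref{lem:gap} there is $h_0$ with
\begin{equation}\label{eq:gap}
\lambda(b)<h_0<mh(a^0)\qquad\text{for all }t\in E\cap W_0.
\end{equation}
At $t^0$, choose periodic points $q_j\in\inte I_{a_j}$ for $1\le j\le d$. In cases (I) and (II), Lemmas \ref{lem:critical} and \ref{lem:horseshoe} let us require that
\begin{equation}\label{eq:weak}
\text{the exponent of $q_2$ exceeds that of $q_j$ for every $j\ne2$,}
\end{equation}
because $\lambda(a_j)/2<h(a_2)$ at $t^0$. The points $q_j$ continue holomorphically in the parameter.

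\begin{lem}\label{lem:letters}
There are an open disc $\mathcal D$ and a smaller concentric closed disc $\mathcal D'$, with real traces $V\supset V'$, an open interval $V^+$ with $\overline V\subset V^+\Subset\inte I_{a^0}$, a number $\eta>0$, a common multiple $n_0$ of $p$ and of the periods of the $q_j$, and a complex neighborhood $\Omega$ of $a^0$, with the following properties. For every large $L\in n_0\N$ there is a set $\Sigma_L$ of at least $L^5e^{h_0L}$ real inverse branches $\sigma:\mathcal D\to\mathcal D'$ of $g^L$, holomorphic in $a\in\Omega$. For real $a\in\Omega$:
\begin{itemize}
\item[(i)] $g^i(\sigma(V))$ is disjoint from $V$ for $0<i<L$, and from $[-\eta,\eta]$ for $0\le i\le L$;
\item[(ii)] the intervals $\sigma(V)$, $\sigma\in\bigcup_L\Sigma_L$, are pairwise disjoint;
\item[(iii)] $g^{n_0}(V^+)\cap V^+=\varnothing$, and in case \textup{(I)} we have $0,q_2\notin\overline{V^+}$.
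\end{itemize}
One element of $\Sigma_L$ has the form $\iota_L=\tau_+\circ\tau_0^i\circ\tau_-$, where $\tau_\pm$ are fixed and $\tau_0$ is the local inverse of $g^{n_0}$ at $q_1$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:horseshoe} at $a^0$ with $q=q_1$. Passing to an iterate gives the required divisibility of $n_0$. Let $\mathcal K$ be the $g$-orbit of the limit set of the $\tau_i$. It is compact, invariant and does not contain $0$, so it is nowhere dense.

By exactness there are $x_*\in\inte I_{a^0}\setminus\mathcal K$, $x'\in U\cap\R$ and $l_\pm\in n_0\N$ with $g^{l_-}(x')=x_*$ and $g^{l_+}(x_*)=q_1$. Let $\tau_-$ and $\tau_+$ be the corresponding local inverses. The point $x_*$ is not periodic. Let $\Gamma$ be the union of $\mathcal K$ and the forward orbits of the points $\tau_0^i(x')$, $i\ge0$, with $x_*$ removed. This is a compact set which contains neither $x_*$ nor $0$.

Center $\mathcal D$ at $x_*$, and consider the branches
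$$\sigma=\tau_+\circ\tau_0^l\circ\omega\circ\tau_0^l\circ\tau_-,$$
where $\omega$ is any composition of the $\tau_i$. Take $\mathcal D$ small, then $l$ large, then $\Omega$ small. The $\tau_i$ contract the hyperbolic metric of $U$ uniformly. So $\sigma(\mathcal D)\subset\mathcal D'$, and all the intermediate images lie in a prescribed neighborhood of $\Gamma$. This gives (i).

By (i), two intervals $\sigma(V)$ which meet have the same first return time to $V$. They then come from the same inverse branch, and (ii) follows. Property (iii) holds for small $V^+$, because $x_*$ is preperiodic but not periodic. The count follows from $S>e^{h_0n_0}$.
\end{proof}

Decreasing $\eta$ and $W_0$, we fix a compact product of intervals $Z$ which, for all $t\in E\cap W_0$, satisfies
$$\overline V\times[-\eta,\eta]\times\{(q_3,\dots,q_d)\}\subset Z\subset\inte(I_{a_1}\times\dots\times I_{a_d}).$$

\subsection{The coupling}

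\begin{defn}
An element $\sigma\in\Sigma_L$ is a \emph{letter} of length $|\sigma|=L$. An \emph{admissible word} is a finite sequence $w=\sigma_1\cdots\sigma_n$ of letters. We put $|w|=\sum|\sigma_i|$, and also write $w$ for the map $\sigma_1\circ\dots\circ\sigma_n$.
\end{defn}

For $\xi\in V'$, the $g$-orbit of $w(\xi)$ reaches $\xi$ at time $|w|$. Before that, it visits $V$ exactly when a letter $\sigma_i$ begins, and it is then in $\sigma_i(V')$. All words are uniformly bounded holomorphic functions on $\mathcal D\times\Omega$. So their derivatives of each order, and those of their fixed points, are locally bounded independently of the word.

Fix $\chi\in C_c^\infty(V)$ with $\chi=1$ near $V'$. In case (I), fix a smooth function $\psi$ which vanishes on the $\delta_0$-neighborhood of $V$, for some $\delta_0>0$, and equals $1$ outside a compact subset of $V^+$. In the other cases let $\psi\equiv1$. Put
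$$\chi_\sigma=\chi(g^{|\sigma|}(x))\,\psi(y)\quad\text{if }x\in\sigma(V),\qquad\chi_\sigma=0\quad\text{otherwise}.$$
This is a smooth function of $(x,y,a)$, and $\|\chi_\sigma\|_{C^k}\le e^{K_k|\sigma|}$. Given \emph{weights} $\theta_\sigma(t)$, we add the coupling
\begin{equation}\label{eq:coupling}
\sum_\sigma\theta_\sigma(t)\chi_\sigma
\end{equation}
to the $y$-component of $P_t$. Define
$$G_\sigma(y)=f^{|\sigma|-1}(f(y)+\theta_\sigma),\qquad G_w=G_{\sigma_n}\circ\dots\circ G_{\sigma_1}.$$
We call the orbit of $y$ along $w$ \emph{clear} if $\psi=1$ near its position whenever a letter of nonzero weight begins. In this case the coupled map sends $(w(\xi),y)$ to $(\xi,G_w(y))$ in $|w|$ steps. Moreover, \eqref{eq:coupling} is then constant in the phase variables near each point of this orbit before its end. Adding multiples of $\chi_\sigma$, for letters $\sigma$ not in $w$, changes nothing near these points.

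We divide $\Sigma_L$ into three kinds of letters. The \emph{idle} letter $\iota_L$ always has weight zero. To each number
$$\pm\exp(-je^{-h_0L}),\qquad j\in\N,\quad L^2\le je^{-h_0L}\le L^4,$$
we assign one \emph{control} letter with this weight. This uses at most $3L^4e^{h_0L}$ letters. The others are \emph{spare}, and have weight zero until they are used. If $\theta$ is real and $|\theta|\le e^{-L^2-1}$, then some control or idle letter $\sigma$ of length $L$ satisfies
\begin{equation}\label{eq:round}
|\theta-\theta_\sigma|\le e^{-h_0L}|\theta|+3e^{-L^4}.
\end{equation}

Let $W\subset W_0$ be a box. Multiply the control weights by a cutoff $\kappa\in C_c^\infty(W)$ which equals $1$ near $E\cap W$, and replace them by zero for $L<L_0$. The supports of the $\chi_\sigma$ are disjoint, so the $C^k$ norm of \eqref{eq:coupling} is $O(\sum_{L\ge L_0}e^{K_kL-L^2})$. Thus the coupling is small when $L_0$ is large.

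\section{Critical return}

The main result of this section is:

\begin{prop}\label{prop:connection}
Let $W\subset W_0$ be a box. There is a small coupling \eqref{eq:coupling}, supported over $W$, which uses no letter shorter than a prescribed bound and leaves infinitely many spare letters unused, with the following property. Almost every point of $E\cap W$ has a neighborhood $W_1$ for which there are words $u,v$ and a disc $O$, centered at $0$ and of radius less than $\eta$, such that:
\begin{itemize}
\item[(i)] $G_u$ is a polynomial in $(y,b)$ and, for parameters in a complex neighborhood of $W_1$, it maps $O$ into a fixed compact subset of $O$;
\item[(ii)] its attracting fixed point $y_u\in O$ satisfies $G_v(y_u)=q_2$ for all $t\in W_1$;
\item[(iii)] the orbits of the points of $O\cap\R$ along $u$, and that of $y_u$ along $v$, are clear. If $t\in E\cap W_1$, then at each time $i$ they are at distance less than $\ell(b)$ from $f^i(I_b)$.
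\end{itemize}
\end{prop}

\subsection{Rescaled returns}

Fix $t^1\in E\cap W$, with second entry $b_1$. Write $\lambda=\lambda(b_1)$ and $\varsigma=\varsigma(b_1)$. By \eqref{eq:gap} we can fix $\vartheta\in(\lambda/h_0,1)$. Apply Lemma \ref{lem:critical} to $b_1$ and $q_2$. All limits below are taken as $n\to\infty$ along the sequence given by that lemma. Let $\Lambda$ be the value of $D_n$ for $\gamma=0$, and $\Lambda'$ its value for $\gamma=q_2(b_1)$. For either target put $z_0=0$ and $z_i=Q_{b_1}^{i-1}(z)$ for $1\le i\le n$.

Take $L\in n_0\N$ with $L=n^{1/3}+O(1)$. Divide the time interval $[0,n]$ into \emph{slots} of length $L$ or $L+n_0$, followed by one interval of length between $L$ and $3L$. In case (I), Lemma \ref{lem:letters}(iii) lets us choose the lengths so that $z_i\notin V^+$ whenever a slot begins at time $i$. We fill each slot with a control or idle letter, and the last interval with an idle letter. A slot is \emph{free} if it begins after time $\vartheta n$. There are at least $(1-\vartheta)n/2L$ free slots.

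Let $y_0,\dots,y_n$ be an orbit along such a word. Write
$$y_0=\frac Y\Lambda,\qquad b=b_1+\frac A{\varsigma\Lambda^2},\qquad y_i=z_i+\frac{D_i}{\Lambda^2}R_i\quad(i\ge1).$$
Write the weight of the slot beginning at time $i$ as $s_iD_{i+1}/\Lambda^2$, and put $s_i=0$ at other times. Then
\begin{equation}\label{eq:R}
\begin{aligned}
R_1&=\Lambda^2(b_1-z)+A/\varsigma-Y^2+s_0,\\
R_{i+1}&=R_i-\epsilon_iR_i^2+A/(\varsigma D_{i+1})+s_i,
\end{aligned}
\end{equation}
where $\epsilon_i=D_i^2/(\Lambda^2D_{i+1})$ has modulus $e^{\lambda(i-2n)+o(n)}$. Since $L^2\ll n\ll L^4$, \eqref{eq:round} gives the following rule for large $n$.
\begin{itemize}
\item[($*$)] Any real value of $s_i$ with $|s_iD_{i+1}|\Lambda^{-2}\le e^{-\lambda n/2}$ can be realized by a letter, with error at most $e^{-h_0L}|s_i|+e^{-n^{5/4}}$.
\end{itemize}
In particular this applies whenever $|s_i|\le1$.

\begin{lem}\label{lem:return}
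Fix $C\in\R$ and one of the two targets. For large $n$, the slots which are not free can be filled so that the following holds. If the free slots carry complex numbers $s_i$ with $\sum|s_i|\le1$, then
$$R_n=C+A-Y^2+\sum_{\rm free}s_i+o(1),\qquad \max_i|y_i-z_i|=o(1),$$
uniformly in these numbers and for $(Y,A)$ in bounded subsets of $\C^2$.
\end{lem}

\begin{proof}
First let $Y=A=0$, and leave the free slots idle. In each other slot, in order of time, use ($*$) to approximate the value of $s_i$ which would give $R_{i+1}=C$. We claim that
\begin{equation}\label{eq:greedy}
|R_i-C|\le e^{\lambda n-h_0\min(i,\vartheta n)+o(n)}+e^{-\lambda n/3}.
\end{equation}
The error before the first slot is $O(|\Lambda|)$. As long as \eqref{eq:greedy} holds, the inequality $h_0\vartheta>\lambda$ gives
\begin{equation}\label{eq:small}
|\epsilon_iR_i|\le e^{-\lambda n/2},\qquad (1+|R_i|)\,|D_{i+1}|\Lambda^{-2}\le e^{-2\lambda n/3}.
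\end{equation}
By the first bound, during one slot the quadratic terms at most double the error and add $o(e^{-\lambda n/3})$ to it. By the second bound, ($*$) applies at the next slot, and multiplies the error by $e^{-h_0L}$ up to a negligible term. The factors $2$ accumulate to $e^{o(n)}$. After time $\vartheta n$, the quadratic terms contribute $O(ne^{-\lambda n/2})$ in total. This proves \eqref{eq:greedy} by induction. In particular $R_n=C+o(1)$.

Now keep these letters, and let $\widetilde R_i$ solve \eqref{eq:R} for general $Y$, $A$ and free $s_i$. The difference $\widetilde R_i-R_i$ starts at $A/\varsigma-Y^2$. At each step it is multiplied by $1-\epsilon_i(R_i+\widetilde R_i)$, and then $A/(\varsigma D_{i+1})$ and any free $s_i$ are added. While the difference is bounded, the factor is $1+O(e^{-\lambda n/2})$. Since $\sum1/|D_i|\le K$, the difference does stay bounded. Since $\sum1/D_i\to\varsigma$, it ends at $A-Y^2+\sum_{\rm free}s_i+o(1)$. The bound on $y_i-z_i$ follows from \eqref{eq:greedy}.
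\end{proof}

For the target $0$ we have $y_n=R_n/\Lambda$. Hence these rescaled returns can be composed.

\subsection{Cancelling the parameter}

\begin{lem}\label{lem:echo}
Let $Y_0(A)$ be a real analytic germ at $0$, and let $r,M\ge1$. There are real numbers $C_1,\dots,C_l$ such that the germs
$$Y_i=C_i+A-Y_{i-1}^2\qquad(1\le i\le l)$$
satisfy $Y_l=O(A^{r+1})$. Moreover, there are $M$ disjoint sets of $r+1$ indices such that, for each set, the Taylor coefficients of $Y_l$ of orders $0,\dots,r$ have invertible Jacobian with respect to the corresponding $C_i$.
\end{lem}

\begin{proof}
Write $Y_i=-\nu_i/2+\phi_i$, with $\nu_i\in\R$ and $\phi_i(0)=0$. The numbers $\nu_1,\nu_2,\dots$ may replace $C_1,C_2,\dots$ as free variables, and
$$\phi_{i+1}=H_1^{\nu_i}(\phi_i),\qquad\text{where}\quad H_1^\nu(\phi)=A+\nu\phi-\phi^2.$$
Here upper indices are labels. Define $H_{j+1}^\nu=H_j^{(-1)^j}\circ H_j^\nu$. Thus $H_j^\nu$ consists of $2^{j-1}$ steps; the first has multiplier $\nu$ and the others have multipliers $\pm1$.

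\begin{clm}
For $j\ge2$ there is $e_j\ne0$ such that
$$H_j^\nu(0)=e_jA^j+O(A^{j+1}),\qquad \partial_\phi H_j^\nu(0)=(-1)^{j-1}\nu\,\big(1+2^{j-1}A+O(A^2)\big).$$
\end{clm}

\begin{proof}[Proof of Claim]
We have $H_2^\nu(0)=-A^2$ and $\partial_\phi H_2^\nu(0)=-\nu(1+2A)$. Assume the claim for $j$. The germ $\phi=H_j^\nu(0)$ does not depend on $\nu$, and $\phi^2=O(A^{j+2})$. Therefore
$$H_{j+1}^\nu(0)=\phi-(1+2^{j-1}A)\phi+O(A^{j+2}),$$
so $e_{j+1}=-2^{j-1}e_j$. The formula for the derivative follows from the chain rule.
\end{proof}

With $e_1=1$ we obtain, for all $j\ge1$,
$$H_j^\nu\big(eA^j+O(A^{j+1})\big)=\big(e_j+(-1)^{j-1}\nu e\big)A^j+O(A^{j+1}).$$
So a nonzero leading coefficient can always be removed. Starting from $\phi_1$, we reach in finitely many steps a germ which is $O(A^{r+1})$. Append $M$ copies of the block
$$H_{r+1}^1=H_r^{(-1)^r}\circ\dots\circ H_2^{1}\circ H_1^{-1}\circ H_1^1,$$
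and finish with $\nu_l=0$. Then $Y_l=O(A^{r+1})$.

Consider one copy, with its input fixed. Vary the first multiplier of its factor $H_j^{(-1)^j}$, where $1\le j\le r$. The derivative of that step is $e_jA^j+O(A^{j+1})$. The later steps multiply it by germs $\nu_i-2\phi_i$, which do not vanish at $0$. The constant term of the output is also free. So the $r$-jet of the output depends submersively on the $C_i$ of this copy. The later copies, with their $C_i$ fixed, multiply variations by the invertible germs $-2Y_i$. Hence each copy contains a set of $r+1$ indices as required.
\end{proof}

\subsection{Persistent connections}

\begin{lem}\label{lem:flat}
Given $t^1\in E\cap W$ and $k\ge1$, there are arbitrarily small $\rho>0$, words $u,v$ in control and idle letters, and a disc $O$, such that \textup{(i)} and \textup{(iii)} of Proposition \ref{prop:connection} hold on the cube of radius $\rho$ about $t^1$, and
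$$|G_v(y_u)-q_2|\le\rho^{k+1}\qquad\text{for all }b\in\C\text{ with }|b-b_1|\le2\rho.$$
\end{lem}

\begin{proof}
Let $u$ be the word of Lemma \ref{lem:return} with target $0$, $C=0$ and idle free slots. For $|A|\le\frac1{10}$, its rescaled map sends $|Y|\le\frac14$ into $|Y|\le\frac15$. So we can take $O=\{|y|<1/(4|\Lambda|)\}$. The function $\Lambda y_u$ converges to the solution $Y_0(A)$ of $Y=A-Y^2$ with $Y_0(0)=0$.

Put $r=3k+2$ and fix $M$ with $M(1-\vartheta)h_0>4(r+2)\lambda$. Let $C_1,\dots,C_l$ be given by Lemma \ref{lem:echo}. Let $v$ be the concatenation of the corresponding $l$ words of Lemma \ref{lem:return}, the last with target $q_2(b_1)$ and the others with target $0$. Denote by $s$ the vector of values in all their free slots, and put
$$\Phi(A,s)=\frac{\Lambda^2}{\Lambda'}\big(G_v(y_u)-q_2(b)\big).$$
This function is holomorphic for $|A|\le\frac1{10}$ and $\|s\|_1\le1$. Note that $q_2(b)-q_2(b_1)=O(\Lambda^{-2})$. Hence $\Phi$ differs uniformly by $o(1)$ from the function $Y_l(A)$ in which each $C_i$ is increased by the sum of the free values in the $i$-th word. Let $\mathcal J(s)$ be the vector of Taylor coefficients of $\Phi(\cdot,s)$ of orders $0,\dots,r$. Then $\mathcal J(0)=o(1)$.

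Using the index sets of Lemma \ref{lem:echo}, form at least $M(1-\vartheta)n/2L$ disjoint $(r+1)$-tuples of free slots. Each tuple has one slot in each word of some index set. By Cauchy's estimates, as long as $\|s\|_1$ stays below a fixed small constant, $\mathcal J$ is a diffeomorphism in the variables of any one tuple on a ball of fixed radius. The bounds for this map and its inverse do not depend on $n$.

Start from $s=0$ and treat the tuples one after another. For each tuple, solve $\mathcal J=0$ exactly in its variables. The solution is real and of size $O(|\mathcal J|)$. Then round it by ($*$). This replaces $|\mathcal J|$ by at most
$$K\big(e^{-h_0L}|\mathcal J|+e^{-n^{5/4}}\big),$$
with $K$ independent of $n$. The total change of $s$ is $o(1)$, so every step is legitimate. Since $Ke^{-h_0L}\le e^{-h_0L/2}$, the choice of $M$ gives $|\mathcal J|\le|\Lambda|^{-r-1}$ at the end.

Now $v$ is a word in control and idle letters, and $\Phi=O(|\Lambda|^{-r-1})$ for $|A|\le1/|\Lambda|$. Put $2\rho=|\varsigma|^{-1}|\Lambda|^{-3}$. On $|b-b_1|\le2\rho$ we get
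$$|G_v(y_u)-q_2|=O(|\Lambda|^{-3k-4})=o(\rho^{k+1}).$$
Finally, (iii) follows from $|y_i-z_i|=o(1)$ and the choice of the slots.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:connection}]
For each large $k$, reserve a long spare letter $\sigma_k$, leaving infinitely many others. By Lemma \ref{lem:flat} and Vitali's covering theorem, finitely many disjoint cubes of that lemma cover $E\cap W$ up to measure $2^{-k}$. Their radii can be as small as we wish. On each cube, of radius $\rho$, let $\theta_{\sigma_k}$ be the function
$$f(q_2)-f(G_v(y_u)),$$
multiplied by a cutoff supported in the cube and equal to $1$ on the concentric cube of radius $(1-2^{-k})\rho$. By Cauchy's estimates, $\|\theta_{\sigma_k}\chi_{\sigma_k}\|_{C^k}$ is at most the largest radius times a constant depending only on $k$ and $\sigma_k$. So the sum of these terms over $k$ is small.

On each inner cube, the word $v\sigma_k$ sends $y_u$ exactly to $q_2$, and (i) and (iii) still hold. By the Borel--Cantelli lemma, almost every point of $E\cap W$ lies in the interior of an inner cube.
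\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In the next two subsections we prove the following local statement.

\begin{prop}\label{prop:local}
For every box $W\subset W_0$ there is a small perturbation $B_W$, supported over $W$, such that for almost every $t\in E\cap W$ the map $P_t+B_W$ has infinitely many sinks meeting $Z$. In case \textup{(I)}, $B_W$ vanishes where $|x-y|<\delta_0$, and $|x-y|<2\ell(b)$ along these sinks.
\end{prop}

\subsection{Sinks in cases (I) and (II)}\label{ss:shear}

Start with the coupling of Proposition \ref{prop:connection}. Take a point of $E\cap W$ to which it applies. We work on a sufficiently small neighborhood of this point, and multiply all new terms by a fixed cutoff in $t$ which equals $1$ there.

By exactness, $0$ has preimages arbitrarily near $q_2$. Pulling one of them back by the local inverse at $q_2$, we obtain points $\zeta_l$, for large $l\in n_0\N$, with $f^l(\zeta_l)=0$ and $f^{n_0}(\zeta_{l+n_0})=\zeta_l$. They are holomorphic on a fixed neighborhood of the parameter, and converge to $q_2$ there.

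For each $j\ne2$, choose two long unused spare letters $\sigma_j',\sigma_j''$. Put
$$w_j=u^N\,v\,\sigma_j'\,\iota_L\,\sigma_j'',\qquad w=w_1w_3\cdots w_d,$$
where $N$ and $L$ will be large. Consider the point whose $x$-coordinate is the fixed point of $w$, with $y=0$ and $x_j=q_j$ for $j\ge3$. Give $\sigma_j'$ the weight
$$f\big(\zeta_{|\sigma_j'|+L+|\sigma_j''|}\big)-f\big(G_v(G_u^N(0))\big).$$
This weight tends to zero in $C^\infty$ as $N,L\to\infty$. With it, $y$ returns to $0$ at the end of each $w_j$, and the orbit is clear. So the point is periodic, with period $|w|$. Along its orbit the derivative is diagonal, and its $y$-entry vanishes at the beginning of each $w_j$.

Let $\xi_j(t)$ be the value of $x_j$ on the orbit when $\sigma_j'$ begins. Fix a small constant $\beta>0$, and add
\begin{align*}
\beta\,(x_j-\xi_j(t))\,\chi_{\sigma_j'}&\quad\text{to the $y$-component},\\
\beta_j(t)\,(y-\zeta_{|\sigma_j''|})\,\chi_{\sigma_j''}&\quad\text{to the $x_j$-component}.
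\end{align*}
These terms vanish on the orbit. The first is small, uniformly in $N$ and $L$.

Take a tangent vector at the beginning of $\sigma_j'$, with $y$-component $0$ and $x_j$-component $1$. When $\sigma_j''$ begins, its $y$-component is $\beta\Pi$, where $\Pi$ is a product of $|\sigma_j'|+L-1$ derivatives of $f$. One step later, its $x_j$-component is
$$\Pi_j+\beta_j\beta\Pi,$$
where $\Pi_j$ is a product of $|\sigma_j'|+L+1$ derivatives of $Q_{a_j}$. We set $\beta_j=-\Pi_j/(\beta\Pi)$.

During this time $y$ follows the orbit of $q_2$. Except for a bounded number of steps, $x_j$ follows the orbit of $q_j$; for $j=1$ this is due to the form of $\iota_L$. The same is true for complex parameters. By \eqref{eq:weak}, $\beta_j$ tends to zero exponentially in $L$ on a fixed complex neighborhood, and hence in $C^\infty$.

With this choice, the derivative along $w_j$ first annihilates the $y$-component, then annihilates the $x_j$-component, and leaves a new $y$-component. It multiplies the remaining components by scalars. Thus the derivative along $w$ maps $\R^d$ into the $y$-axis, which lies in its kernel. It is nilpotent, so the orbit is a sink. Its initial point lies in $Z$.

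Countably many of these neighborhoods cover almost all of $E\cap W$. Carry out the construction infinitely many times on each, always with new spare letters. The constructions do not affect one another, and they give distinct sinks. Their sum with the original coupling is $B_W$.

In case (I), every term contains a factor $\chi_\sigma$, so $B_W=0$ where $|x-y|<\delta_0$. At time $i$ along a sink, $x$ lies in $f^i(I_b)$, and $y$ is at distance less than $\ell(b)$ from this interval. This proves Proposition \ref{prop:local} in cases (I) and (II).

\subsection{Sinks in case (III)}

Here the $x$-direction will be contracted by passing through the critical point of $g$. We begin with some choices at $t^0$, which continue over $W_0$.

Take $e\in\inte V'$ and $l_0\in n_0\N$ with $g^{l_0}(e)=0$. Decrease $\eta$ so that this orbit does not meet $[-\eta,\eta]$ earlier. Take a non-periodic preimage $y'\in\inte I_b$ of $q_2$ under an iterate of $f$. Let $\psi_1\in C_c^\infty(-\eta,\eta)$ equal $1$ near $0$. Let $\psi_2$ be a smooth function which equals $1$ near $y'$ and $0$ near the finite orbit of $f(y')$.

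\begin{clm}
Let $c$ be typical with $p(c)=1$, and let $O'\subset I_c$ be an open interval. Suppose that $\xi_i\to\xi\in I_c$ and $l_i\to\infty$. Then for almost every small $s$ there is $i$ with $Q_c^{l_i}(\xi_i+s)\in O'$. The required smallness is locally uniform in $c$.
\end{clm}

\begin{proof}[Proof of Claim]
A neighborhood of $I_c$, of locally uniform size, is mapped into $I_c$ by an iterate. By (T2), $1_{O'}\circ Q_c^l$ converges weakly in $L^2$ of this neighborhood to the constant $\mu_c(O')>0$. Translation is continuous in $L^2$, so the functions $s\mapsto1_{O'}(Q_c^{l_i}(\xi_i+s))$ have the same weak limit. They cannot all vanish on a set of positive measure.
\end{proof}

\emph{Step 1: from the critical line to $V$.} Add $\beta\kappa(t)\psi_1(x)\psi_2(y)$ to the $x$-component of $P_t$. Let $\Xi_l(y)$ be the $x$-coordinate of the $l$-th iterate of $(0,y)$. For $t\in E\cap W$ we have
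$$\Xi_l(q_2)=g^l(0),\qquad \Xi_l(y')=g^{l-1}(g(0)+\beta).$$
By Lemma \ref{lem:letters}(iii), $g^l(0)$ lies on one fixed side of $V$ for infinitely many $l$. By the Claim, for almost every small $\beta$, the point $\Xi_l(y')$ lies on the other side for one of these $l$. Using Fubini's theorem, fix a small $\beta$ for which this happens at almost every $t\in E\cap W$.

Fix such $t$ and $l$. Then $\Xi_l(\inte I_b)\supset V$. The limit set generated by two idle letters has positive Hausdorff dimension, whereas the critical values of a $C^\infty$ function on an interval have dimension zero \cite{S}. So there is $y^0\in\inte I_b$, outside the critical orbit of $f$, such that $\Xi_l'(y^0)\ne0$ and $\Xi_l(y^0)$ belongs to this limit set.

As in \S\ref{ss:shear}, there are inverse branches $\zeta_i$ of $f^i$, for large $i\in n_0\N$, which converge to $q_2$ on a fixed complex neighborhood of $(y^0,b)$. By the implicit function theorem, there are a long idle word $\omega$ and a smooth function $\mathcal Y(\xi,t)$, with values close to $y^0$, such that
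$$\Xi_l(\mathcal Y(\xi,t))=\omega(\xi)$$
for $\xi\in V$ and all nearby parameters.

\emph{Step 2: entering $O$.} Cover almost all of $E\cap W$ by disjoint boxes on each of which such data $l,\omega,\mathcal Y$ exist. On each of them add the coupling of Proposition \ref{prop:connection}, using only letters longer than $l$ and $l_0$. By Lemma \ref{lem:letters}(i), a point of $\sigma(V)$ visits neither $V$ nor $[-\eta,\eta]$ during the next $|\sigma|-1$ steps. So this coupling vanishes near the first $l$ points of the orbits in Step 1, and near the orbit from $e$ to $0$. Conversely, the term added in Step 1 vanishes along admissible words.

Give a further long spare letter $\sigma$ a constant weight $s$, cut off near the boundary of the box. Let $t\in E$ be a parameter with words $u,v$ and disc $O$. Let $x_u$ be the fixed point of $u$, and put $\xi_i=\sigma\iota_i(x_u)$. The orbit of $(0,\mathcal Y(\xi_i,t))$ follows $\omega\sigma\iota_i$ after its first $l$ steps. At the end of this word its $y$-coordinate is
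\begin{equation}\label{eq:capture}
f^{|\sigma|+i-1}\Big(f^{l+|\omega|+1}\big(\mathcal Y(\xi_i,t)\big)+s\Big).
\end{equation}
The points $\xi_i$ converge as $i\to\infty$. By the Claim and Fubini's theorem, we can fix a small $s$ such that, for almost every such $t$, the point \eqref{eq:capture} lies in $O$ for some $i$. This condition is open in $t$ and $\xi_i$.

\emph{Step 3: closing the orbit.} Work near one of these parameters, with a long unused spare letter $\sigma'$. Put
$$\xi(t)=\sigma\,\iota_i\,u^N\,v\,\sigma'\,\iota_L(e),\qquad y_*(t)=\mathcal Y(\xi(t),t).$$
As $N\to\infty$, $\xi$ tends to $\xi_i$ uniformly in $L$. The functions $y_*$ are bounded in every $C^k$ norm. So for large $N$, the orbit of $(0,y_*)$ is in $V\times O\subset Z$ when $u^N$ begins. Its $y$-coordinate $\hat y(t)$ at the beginning of $\sigma'$ tends to $q_2$ in $C^\infty$ as $N\to\infty$. Give $\sigma'$ the weight
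$$f\big(\zeta_{|\sigma'|+L+l_0}(y_*)\big)-f(\hat y),$$
with a fixed cutoff in $t$. This weight is small for large $N$ and $L$, and it makes $(0,y_*)$ periodic.

At every point of this orbit, the $y$-component of the map has zero derivative in $x$. So the derivative over a period is triangular. Its $x$-entry vanishes because $g'(0)=\psi_1'(0)=0$. Its $y$-entry tends to zero as $N\to\infty$ with $L$ fixed. Thus the orbit is a sink. Repeating this step with new spare letters, as in \S\ref{ss:shear}, completes the proof of Proposition \ref{prop:local}.

\subsection{Conclusion}

We impose two last conditions on the neighborhood $W_0$ of $t^0$.

Suppose that $p=1$. By exactness, if $W_0$ is small there is $l$ with the following property for $t\in E\cap W_0$. Every interval of length $\varepsilon$ in $I_{a_j}$ contains two points which the $l$-th iterate of the $j$-th factor sends to opposite sides of a fixed neighborhood of the $j$-th side of $Z$. If $B_W$ is small enough, the Poincar\'e--Miranda theorem shows that the $l$-th image of every cube of side $\varepsilon$ in $\prod_jI_{a_j}$ contains $Z$. Such a cube therefore meets the basins of our sinks. By Poincar\'e recurrence, it cannot lie in the support of an invariant probability measure.

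In case (I), we use Lemma \ref{lem:gap}(ii) to shrink $W_0$ so that every typical $c\in W_0$ satisfies
\begin{equation}\label{eq:deeper}
p(c)=p,\qquad\text{or else}\qquad p(c)>p\ \text{ and }\ 2\ell(c)<\delta_0.
\end{equation}

Now cover $E$ by disjoint boxes, each contained in the neighborhood $W_0$ of some point of $E$. Let $B^{(p)}$ be the sum of the corresponding perturbations $B_W$. In cases (II) and (III), $B^{(1)}$ proves Theorem \ref{thm:several}, because almost every exact parameter is typical with period one.

\begin{proof}[Proof of the Main Theorem]
In case (I), put $B=\sum_{p\ge1}B^{(p)}$. Each term vanishes near $\{x_1=x_2\}$, and the series converges in $C^\infty$. So $B$ and its derivative vanish on the diagonal of $\R^d$. If $a$ is regular, the sink of $Q_a$, placed on the diagonal, is therefore a sink of $F_a$.

Let $a$ be typical, with period $p$. Outside a null set of such $a$, the perturbation $B^{(p)}$ alone produces infinitely many sinks, along which $|x-y|<2\ell(a)$. Suppose that $a$ also lies in a box constructed for some $p'\ne p$. By \eqref{eq:deeper}, $p'<p$ and the perturbation attached to that box vanishes near these sinks. So they are sinks of $F_a$, and (ii) follows. Almost every parameter is regular or typical, which gives (i). If $p=1$, then $a$ lies in no other box, and (iii) was shown above.
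\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Take the family of the Main Theorem. Choose a compact set of parameters with sinks whose complement in $[-\frac14,2]$ has measure less than $\varepsilon$. By compactness and the persistence of sinks, every $C^1$-close family has a sink at each of these parameters. Polynomial families are dense in the $C^k$ norm.
\end{proof}

\end{document}
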